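# The sharp $L^1$ uncertainty principle for band-limited functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the largest fraction of the $L^1$ norm of a band-limited function that a set of given measure can carry. The answer is given by the blow-up time of an explicit Painlevé III equation. The extremal function factors as $\Phi(z)\Phi(-z)$, where $\Phi$ solves the prolate spheroidal equation with an added drift term. We also prove that the extremal sets are intervals for every exponent $0<p<\infty$, for band-limited functions and for trigonometric and algebraic polynomials.

## 1. Introduction

Let $PW^p_\sigma$ be the space of entire functions of exponential type at most $\sigma$ that belong to $L^p(\mathbb R)$. Put
$$\Lambda(\ell)=\sup\Big\{\frac{\int_E|f|}{\int_{\mathbb R}|f|}:\ 0\ne f\in PW^1_\sigma,\ E\subset\mathbb R,\ \sigma|E|=2\ell\Big\}.$$
By scaling, this does not depend on $\sigma$. The problem of bounding $\Lambda$ goes back to Logan [Lo] and Donoho–Stark [DS]. It underlies signal recovery by $L^1$ minimisation.

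### Previous results

- Logan's inequality gives $\Lambda(\ell)\le 2\ell/\pi$. Versions involving the local density of $E$ are in [DL, HL].
- The Hörmander–Bernhardsson constant $\mathscr C=0.5409\ldots$ improves this to $\Lambda(\ell)\le2\mathscr C\ell/\pi$. This is sharp as $\ell\to0$ and vacuous for $\ell>2.91$. Bondarenko, Ortega-Cerdà, Radchenko and Seip [BORS] identified the extremal function for $\mathscr C$, and Littmann [Li] expressed $\mathscr C$ through a Painlevé equation. These papers, and the higher-dimensional extensions [G, GRR], concern point evaluation.
- Malykhin and Ryutin [MR] showed that, for all sufficiently large $n$, the least measure of a set carrying half the $L^1$ norm of a trigonometric polynomial of degree at most $n$ is $\pi/(n+1)$. Their analogue for entire functions reads $\Lambda(\pi/2)=1/2$. To my knowledge this was the only known value of $\Lambda$.
- In $L^2$, the problem for an interval was solved by Slepian and Pollak [SP], with asymptotics by Fuchs [F]. Abreu and Speckbacher [AS] recently proved the Donoho–Stark conjecture that intervals are optimal, and its analogue on the circle; see also [Z].
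- In the uniform norm, the sharp inequalities are those of Remez and of Tikhonov–Yuditskii [TY].

### New results

For $\nu>0$, let $\psi$ be the solution, analytic at $0$, of
$$(t\psi')'=t\sinh\psi\cosh\psi+\nu\cosh\psi,\qquad\psi(0)=0.\tag{1}$$
It exists and is unique by Picard iteration in a small disc. The function $e^\psi$ solves Painlevé III. Let $[0,T(\nu))$ be the maximal interval of existence. Since $\psi'(0)=\nu$, equation (1) gives $\psi'>0$ throughout.

**Theorem 1.**

(a) $T$ is a decreasing bijection of $(0,\infty)$, and $\Lambda(T(\nu))=1/(1+\nu)$. Thus every $f\in PW^1_\sigma$ satisfies the sharp inequality
$$\int_{\mathbb R\setminus E}|f|\ \ge\ \nu\int_E|f|\qquad\text{whenever }\sigma|E|\le2T(\nu).$$

(b) Normalise $|E|=2$ and $\sigma=\ell$, and put $\mu=1/(2\Lambda(\ell))$. Up to translations, null sets and constant factors there is exactly one extremal pair. It is $E=(-1,1)$ and $f(z)=\Phi(z)\Phi(-z)$, where $\Phi$ is entire and, for some real $\chi$,
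$$(z^2-1)\Phi''+2(z-\mu)\Phi'+\big(\tfrac{\ell^2}4z^2-\chi\big)\Phi=0.\tag{2}$$

(c) As $\ell\to\infty$, $\ 1-\Lambda(\ell)\sim4\sqrt{2\ell/\pi}\;e^{-\ell}$.

For $\nu=1$ the solution of (1) is $\sinh\psi=\tan t$, which recovers $\Lambda(\pi/2)=1/2$. Setting $\mu=0$ in (2) gives the prolate equation of the $L^2$ theory.

**Theorem 2.** Let $0<p<\infty$ and $N\ge1$. Consider one of the following settings:

1. $X=\mathbb R/2\pi\mathbb Z$ and $\mathcal F=\{P(e^{ix}):\deg P\le N\}$;
2. $X=\mathbb R$ and $\mathcal F=PW^p_\sigma$;
3. $X=[-1,1]$ and $\mathcal F$ the complex polynomials of degree at most $N$.

Let $0<s<|X|$. The supremum of $\int_E|f|^p/\int_X|f|^p$ over $0\neq f\in\mathcal F$ and $E\subset X$ with $|E|=s$ is attained. Up to a null set, every extremal $E$ is an arc in case 1, an interval in case 2, and $[-1,s-1]$ or $[1-s,1]$ in case 3.

For $p=2$, the optimality of intervals in cases 1 and 2 is the theorem of [AS]. Case 3 identifies the extremal sets in the $L^p$ Remez inequality.

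**Corollary 3.** For every $n\ge1$, the least measure of a set carrying half the $L^1$ norm of a nonzero polynomial of degree at most $n$ is

- $\pi/(n+1)$ for trigonometric polynomials;
- $1-\cos\frac{\pi}{n+2}$ for algebraic polynomials on $[-1,1]$.

The first statement removes the restriction to large $n$ in [MR]. The second replaces the recovery threshold $(n+1)^{-2}$ of [NT] by the exact one; see also [BKP].

### Method

The key idea comes from [BORS]. If the zeros of an $L^1$ extremal function are distributed alternately between two factors, then $L^1$ orthogonality becomes a Wronskian identity. Section 3 carries this out for concentration.

Section 4 combines the factorisation with the positivity argument from the Markov–Akhiezer–Krein moment problem [AK] and the standard Lax pair method. The search for a Painlevé equation was prompted by [Li].

Section 2 follows the plan of [AS], namely a second variation in the zeros and a passage from the circle to the line. We observe that the second variation has the same form for every $p$, and we diagonalise it using Loewner-type vector fields.

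We use the following standard facts about $0\neq f\in PW^p_\sigma$ [B]. It tends to $0$ on $\mathbb R$, satisfies $|f(x+iy)|\le\|f\|_\infty e^{\sigma|y|}$, and has $O(R)$ zeros in $|z|\le R$. By the Plancherel–Pólya inequality, $\sum_{n\in\mathbb Z}\max_{[n,n+1]}|f'|^p<\infty$.

## 2. Proof of Theorem 2 and Corollary 3

Let $\lambda$ be the supremum. In cases 1 and 3 it is attained by compactness, and $\lambda>s/|X|$. Attainment in case 2 is proved in Step 7.

Let $(f,E)$ be any extremal pair. Then $0<\lambda<1$. With $w=1_E-\lambda$ we have
$$\int_Xw|g|^p\le0\quad(g\in\mathcal F),\qquad\int_Xw|f|^p=0.\tag{3}$$
The function $|f|^2$ is real-analytic and nonconstant. After multiplying $f$ by a constant and changing $E$ by a null set, we therefore have $E=\{|f|>1\}$. This is a finite union of intervals.

### Step 1. The zeros are real

Suppose $B$ is continuous, unimodular and nonconstant on $X$, and $Bf\in\mathcal F$. Put $g_\zeta=(1-\zeta B)f$ for $|\zeta|=1$. The average of $|g_\zeta|^p$ over $\zeta$ is a constant multiple of $|f|^p$. By (3), every pair $(g_\zeta,E)$ is then extremal, so $|g_\zeta|$ is bounded below on $E$. But we can choose $\zeta$ so that $g_\zeta$ vanishes at an interior point of $E$. Hence no such $B$ exists.

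Take for $B$ a Blaschke factor or its reciprocal, or $e^{ix}$ in case 1, or $\overline{f(\bar z)}/f(z)$ in case 2. It follows that in case 1 the polynomial $P$ has $N$ zeros on the unit circle. In cases 2 and 3, $f$ is a constant multiple of a real function with only real zeros.

Let $x_j$ be the distinct zeros of $f$, and let $\gamma_j$ be $p$ times their multiplicities. Put $S(x)=2\sin(x/2)$ in case 1 and $S(x)=x$ otherwise. Write
$$\kappa=S'/S,\qquad\kappa_j(x)=\kappa(x-x_j),\qquad U=|f|^p=e^u.$$
In cases 1 and 3, $u'=\sum\gamma_j\kappa_j$. In case 2, Hadamard factorisation gives
$$u'(x)-u'(y)=\sum\gamma_j(\kappa_j(x)-\kappa_j(y)).$$
In all cases $u''<0$ away from the zeros.

In case 3, extend $w$ by zero to $\mathbb R$. Let $d_e$ be the jump of $w$ at a discontinuity $e$. Call $e$ *free* unless it is $\pm1$ in case 3. At a free point $U(e)=1$, and strict concavity gives $u'(e)\ne0$ and $d_e=\operatorname{sgn}u'(e)$. Define
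$$M(z)=\sum_ed_eU(e)\,\kappa(e-z).$$

### Step 2. $M<0$ in the interior of $E$

In cases 1 and 2, $M(y)=\int_{X\setminus E}\kappa'(x-y)\,dx<0$ for $y\in E$.

In case 3, apply (3) to $f(\alpha x+\beta)$ and differentiate at $(\alpha,\beta)=(1,0)$. This gives
$$\sum d_eU(e)=\sum e\,d_eU(e)=0.$$
So $M=O(z^{-3})$ at infinity, and there is a step function $\tilde w$ supported in $[-1,1]$ with jumps $d_eU(e)$ and integral zero. Inside $(-1,1)$ it has the same jumps as $1_E$. Hence $\tilde w=1_E-s/2$ there. For interior points $y$ of $E$ we get
$$M(y)=\int_{\mathbb R}\frac{\tilde w(x)-\tilde w(y)}{(x-y)^2}\,dx<0.$$

Comparing the jumps of $w$ and $\tilde w$ at $\pm1$ also shows that each of $U(\pm1)$ equals either $\frac{1-s/2}{1-\lambda}>1$ or $\frac s{2\lambda}\in(0,1)$. In particular $U(\pm1)\notin\{0,1\}$.

### Step 3. Variation with $E$ fixed

Vary the constant factor and finitely many zeros of $f$:
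$$u_\theta=u+\theta_0+\sum_j\gamma_j\log\Big|\frac{S(x-x_j+\theta_j)}{S(x-x_j)}\Big|,\qquad F(\theta)=\int we^{u_\theta}.$$
Since $w$ is constant near each zero, $F$ is smooth near $0$. To see this, use a partition of unity and translate the variable near each moving zero.

By (3), $F$ has the maximum value $0$ at $\theta=0$. Therefore
$$\int wU=\int wU\kappa_j=\int wU\kappa_j\kappa_k=0\qquad(j\ne k).\tag{4}$$
The last equality holds because $\kappa_j\kappa_k$ is a linear combination of $1,\kappa_j,\kappa_k$. Thus all second derivatives of $F$ at $0$ vanish, except possibly the $F_{jj}$ with $j\neq0$.

In the integral for $\partial F/\partial\theta_j$, the parameter $\theta_j$ only translates the locally integrable factor $(|S|^{\gamma_j}\kappa)(x-x_j)$. Moving the next derivative onto the remaining factor gives
$$F_{jj}(0)=-\gamma_jM(x_j)-\gamma_j\int wU\kappa_j\,(u'-\gamma_j\kappa_j)=-\gamma_jM(x_j),\tag{5}$$
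where the integral vanishes by (4).

In case 2 this last step involves termwise integration. There, for some constant $c_j$,
$$\kappa_j(u'-\gamma_j\kappa_j)=c_j\kappa_j+\sum_{k\ne j}\frac{\gamma_k\kappa_k}{x_k-x_j},$$
so it suffices to check that $\sum_k\frac{\gamma_k}{1+|x_k|}\int U|\kappa_k|<\infty$. The $O(R)$ bound on the number of zeros shows that
$$\sum_{k:\,|x-x_k|\ge1}\frac{\gamma_k}{(1+|x_k|)|x-x_k|}\qquad\text{and}\qquad\sum_{x_k\in[n,n+1)}\frac{\gamma_k}{1+|x_k|}$$
are bounded uniformly in $x$ and $n$. The first bound handles the range $|x-x_k|\ge1$. The remaining range is handled by the second bound, the Plancherel–Pólya inequality, and the estimate
$$\int_{|x-x_k|<1}U|\kappa_k|\le\tfrac2p\max_{|x-x_k|\le1}|f'|^p.$$

### Step 4. Variation with $E$ moving

Let $E_\theta$ be obtained by moving each free endpoint of $E$ along the solution of $u_\theta=0$. Put
$$H(\theta)=s+\int_{E_\theta}(e^{u_\theta}-1)-\lambda\int_Xe^{u_\theta}=F(\theta)+\int(1_{E_\theta}-1_E)(e^{u_\theta}-1).$$
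By (5), $H=\frac12Q+O(|\theta|^3)$, where
$$Q(\theta)=\sum_{e\text{ free}}\frac{R_\theta(e)^2}{|u'(e)|}-\sum_j\gamma_j\theta_j^2M(x_j),\qquad R_\theta=\theta_0+\sum_j\gamma_j\theta_j\kappa_j.$$
Since $\partial|E_\theta|/\partial\theta_0>0$, the condition $|E_\theta|=s$ defines a smooth hypersurface. On it, $H\le0$ by the definition of $\lambda$. So $Q\le0$ on a hyperplane, and
$$Q\text{ is not positive definite on any two-dimensional subspace.}\tag{6}$$

### Step 5. $E$ is connected

Suppose $E$ has at least two components. Let $y_1,y_2$ be the maximum points of $U$ on two of them.

*Cases 1 and 2.* For real $\beta_1,\beta_2$, put $v=\beta_1\kappa(x-y_1)+\beta_2\kappa(x-y_2)$. Since $u'(y_k)=0$, partial fractions give $u'v=R_\theta$ with $\theta_j=v(x_j)$ and a suitable $\theta_0$. Hence
$$Q=\sum_{e\text{ free}}d_eu'(e)v(e)^2-\sum_j\gamma_jv(x_j)^2M(x_j).$$
This is minus the sum of the residues of $u'v^2M$ at the free points and the zeros of $f$. The sum of all residues is zero. On the circle this holds because $M\to0$ at $\pm i\infty$. Thus
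$$Q=\sum_{k=1}^2\beta_k^2\,u''(y_k)M(y_k).$$
By Step 2 this form is positive definite, contradicting (6).

On the line, $\theta$ has infinitely many entries, and $u'v=\sum\gamma_jv(x_j)\kappa_j$ converges absolutely. Let $R_n$ be the partial sums. Applying the residue theorem to the rational function $R_nvM$ and letting $n\to\infty$ proves the formula for $Q$. The forms in $(\beta_1,\beta_2)$ obtained by truncating $\theta$ converge to this form. One of them is therefore positive definite, and (6) applies to it.

*Case 3.* Let $v=O(z)$ be a real rational function whose finite poles are simple and lie at zeros of $u'$. The same computation shows that $Q$ is the sum of the residues of $u'v^2M$ at $\pm1$ and the poles of $v$. Choose $v_k$ as follows.

- If $|y_k|<1$, take $v_k=(x^2-1)/(x-y_k)$. The residue of $u'v_k^2M$ at $y_k$ is $(1-y_k^2)^2u''(y_k)M(y_k)>0$.
- If $y_k=1$ and $u'(1)>0$, take $v_k=x+1$. The residue at $1$ is $4(1-\lambda)U(1)u'(1)>0$.
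- If $y_k=1$ and $u'(1)=0$, take $v_k=(x+1)(\eta+\frac1{x-1})$. Here $u'M$ is holomorphic and nonzero at $1$, so the residue is a nonconstant affine function of $\eta$. Choose $\eta$ to make it positive.

The case $y_k=-1$ is symmetric. Each $v_k$ vanishes on $\{\pm1\}\setminus\{y_k\}$, and $u'v_k$ is holomorphic at $y_k$. So for $v=\beta_1v_1+\beta_2v_2$ there are no further contributions and no cross terms. Again $Q$ is positive definite, contradicting (6).

### Step 6. In case 3, $E$ contains an endpoint

Suppose $E=(\alpha,\beta)$ with $-1<\alpha<\beta<1$. Choose $y\in E$ with $\int_{-1}^y(1_E-s/2)=0$. Then $E$ occupies the proportion $s/2$ of each of $[-1,y]$ and $[y,1]$. By affine invariance, the inequality in (3) holds on each piece. For $f$ it must be an equality on both.

By symmetry we may assume that $f$ has a zero $x_j>y$. The first variation on $[-1,y]$ gives
$$\int_{-1}^ywU\,(\kappa_j-\kappa_j(\alpha))=0.$$
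But the integrand is negative almost everywhere, a contradiction.

### Step 7. Attainment in case 2

Take pairs $(f_n,E_n)$ whose ratios tend to $\lambda$. Multiply $f_n$ by a dilated band-limited Schwartz function and truncate $E_n$. We may then assume that $f_n$ is rapidly decreasing of type at most $\sigma+1/n$, and that $E_n$ is bounded with $|E_n|\le s$. Periodise $f_n$ with a period $L_n\to\infty$ so large that the ratio changes by $o(1)$.

Case 1 now gives $L_n$-periodic trigonometric polynomials $P_n$ of type at most $\sigma+1/n$ with
$$\int_{-L_n/2}^{L_n/2}|P_n|^p=1,\qquad\int_{-s/2}^{s/2}|P_n|^p\ge\lambda-o(1).$$
By Bernstein's inequality, $|P_n|\ge\frac12\|P_n\|_\infty$ on an interval of length $1/(\sigma+1)$. Hence $|P_n(x+iy)|\le Ce^{(\sigma+1/n)|y|}$. A subsequence converges locally uniformly. By Fatou's lemma, the limit lies in $PW^p_\sigma$ and is extremal. This proves Theorem 2. ∎

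### Proof of Corollary 3

In the trigonometric case let $q=\cos(n+1)x$ and $I=\{|x|<\frac\pi{2n+2}\}$. In the algebraic case let $q$ be the Chebyshev polynomial of the second kind of degree $n+1$, and let $I=(\cos\frac\pi{n+2},1]$. It is classical that $\operatorname{sgn}q$ is orthogonal to the polynomials of degree at most $n$.

By Theorem 2 and Step 1, the problem with $p=1$ and $s=|I|$ has an extremal pair $(f,I)$ with $f$ real and positive on $I$. Therefore
$$\int_If=-\int_{X\setminus I}f\operatorname{sgn}q\le\int_{X\setminus I}|f|.$$
Equality holds for $q/(\cos x-\cos\frac\pi{2n+2})$ and $q/(x-\cos\frac\pi{n+2})$ respectively. So the maximal fraction for measure $|I|$ is exactly $1/2$. A smaller set cannot carry half the norm, since enlarging it would give more than half. ∎

## 3. Factorisation of the extremal function

From now on $p=1$, $\sigma=\ell$, $I=(-1,1)$, $\lambda=\Lambda(\ell)$ and $\mu=1/(2\lambda)$. We write $z=x+iy$.

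By Section 2, after a translation every extremal pair has $E=I$. Up to a constant factor, $f$ is real, is positive on $[-1,1]$, has only real zeros, and satisfies $f(1)=f(-1)$. The first variation of (3) gives
$$\int hg=0\quad(g\in PW^1_\ell),\qquad h=\lambda\operatorname{sgn}f-1_I.\tag{7}$$

The zeros of $f$ are simple. Indeed, a multiple zero $x_0$ would allow $g=(1-x^2)f/(x-x_0)^2$ in (7), and then $hg<0$ almost everywhere.

Let $f_1$ be another extremal function that is positive on $I$. Then (7) gives $\int f_1\operatorname{sgn}f=\|f_1\|_1$. So $f_1$ and $f$ have the same zeros, and $f_1=Ce^{\beta z}f$ with $\beta$ real. The values at $\pm1$ force $\beta=0$. Thus $f$ is unique up to a constant, and hence even.

Normalise $f(0)=1$, and let $1<\tau_1<\tau_2<\cdots$ be the positive zeros. Following [BORS], put
$$\Phi(z)=\prod_{n\ge1}\Big(1+(-1)^n\frac z{\tau_n}\Big),\qquad\text{so that}\quad f(z)=\Phi(z)\Phi(-z).$$
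This is a real entire function of finite order. Define also
$$\rho(z)=\Big(\frac{z+1}{z-1}\Big)^{\mu/2},\qquad\omega=\rho^2,\qquad G(z)=-i\,\frac{\Phi(-z)}{\Phi(z)}.$$
Here $\rho$ is holomorphic off $[-1,1]$, with $\rho(\infty)=1$ and $\rho(-z)=1/\rho(z)$.

**Lemma 4.** We have
$$(z^2-1)\big(\Phi'(z)\Phi(-z)+\Phi'(-z)\Phi(z)\big)-2\mu f(z)=-2\mu f(1).\tag{8}$$
Moreover $\operatorname{Re}G>0$ for $y>0$, and for each $\varepsilon>0$,
$$\log(\omega/G)=O(e^{-\ell y})\quad\text{uniformly for }y\ge\varepsilon.\tag{9}$$

*Proof.* Integrating the step function $h$ by parts gives
$$\Theta(z):=\mu\int\frac{h(\xi)\,d\xi}{(\xi-z)^2}=\frac{\Phi'(z)}{\Phi(z)}+\frac{\Phi'(-z)}{\Phi(-z)}-\frac{2\mu}{z^2-1}=\Big(\log\frac\omega G\Big)'.$$
For $y>0$, put $\delta=\min(\ell,1/y)$ and $\zeta=\xi-z$. As a function of $\xi$,
$$\zeta^{-2}\Big[1-e^{-i\ell\zeta}\Big(1+\frac\ell\delta(e^{i\delta\zeta}-1)\Big)\Big]$$
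belongs to $PW^1_\ell$. By (7) we may subtract it from the kernel $\zeta^{-2}$. This gives
$$|\Theta(z)|\le Ce^{-\ell y}(1+1/y).\tag{10}$$

The function $D=(z^2-1)f\Theta$ is even and entire, and it is $O((1+|z|)^2(1+1/|y|))$. The sub-mean value property of $|D|^{1/2}$ removes the factor $1+1/|y|$, so $D$ is a polynomial. Since the Fourier transform of $f$ is bounded, $f(iy)=O(e^{\ell y}/y)$, and so $D(iy)=O(y)$. Being even, $D$ is constant. Evaluating it at $1$ gives (8).

Each partial product of $\Phi(-z)/\Phi(z)$ has real interlacing zeros and poles, and has positive derivative at $0$. It therefore maps the upper half-plane into itself. Hence $\operatorname{Re}G>0$, and $\arg G$ is the Poisson integral of $-\frac\pi2\operatorname{sgn}f$.

Apply (7) to $(1-\cos\ell\xi/\cosh\ell y)\,y/(\xi^2+y^2)$. This shows that the Poisson integral of $h$ at $iy$ tends to $0$ as $y\to\infty$. The same holds for $1_I$, so $\arg G(iy)\to0$. Since $|G(iy)|=1$, we get $\log(\omega/G)(iy)\to0$. Integrating (10) now gives (9). ∎

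By (9), $|G|\asymp1$ for $y\ge1$. Since $|\Phi(\pm z)|^2=|f|\,|G|^{\mp1}$, and using Phragmén–Lindelöf in the strip $|y|\le1$, we obtain $|\Phi(z)|\le Ce^{\ell|y|/2}$ everywhere. For $y\ge1$ we also have
$$\omega\Phi(z)+i\Phi(-z)=(\omega-G)\Phi(z)=O(e^{-\ell y/2}).$$
Consequently the function
$$g(z)=e^{-i(\ell z/2+\pi/4)}\big(\rho\,\Phi(z)+i\rho^{-1}\Phi(-z)\big)\tag{11}$$
is bounded for $|z|\ge2$, and hence holomorphic at $\infty$. Since $|\Phi(\pm iy)|^2=f(iy)=o(e^{\ell y})$, we have $g(\infty)=0$. Also $g(\tau_1)\ne0$, so $g\not\equiv0$.

**Proof of Theorem 1(b).** Uniqueness was shown above. Put $\mathcal L\Phi=(z^2-1)\Phi''+2(z-\mu)\Phi'$. Differentiating (8) gives
$$(\mathcal L\Phi)(z)\,\Phi(-z)=(\mathcal L\Phi)(-z)\,\Phi(z).$$
The functions $\Phi(z)$ and $\Phi(-z)$ have no common zeros. So $V=\mathcal L\Phi/\Phi$ is real, even and entire.

The function $k=\rho\Phi$ solves
$$((z^2-1)k')'=\Big(V+\frac{\mu^2}{z^2-1}\Big)k.$$
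By evenness so does $k(-z)$, and hence so does $e^{i\ell z/2}g(z)$. Substituting this last solution gives $V=-\ell^2z^2/4+O(|z|)$ at infinity. As $V$ is even and entire, $V=-\ell^2z^2/4+\chi$. This is (2). ∎

## 4. The Painlevé equation

We keep $\ell$ and $\mu$ fixed and put $\nu=2\mu-1=1/\Lambda(\ell)-1>0$. We will prove that $T(\nu)=\ell$.

### Positivity

Write
$$\omega(z)=1+\int_0^\infty m(s)e^{izs}\,ds\quad(y>0),\qquad m(s)=\frac1{2\pi}\oint\omega(z)e^{-izs}\,dz,$$
where the contour surrounds $[-1,1]$ clockwise. The function $m$ is entire, and $m(s)=O(e^{\varepsilon s})$ as $s\to+\infty$ for every $\varepsilon>0$. On $L^2(-t/2,t/2)$ define
$$W_t\phi(s)=\phi(s)+\int_{-t/2}^sm(s-s')\phi(s')\,ds',\qquad\mathcal R\phi(s)=\phi(-s).$$

**Lemma 5.** For $0<t<\ell$, the operators $W_t\pm i\mathcal R$ are invertible.

*Proof.* Let $\phi\in L^2(-\ell/2,\ell/2)$ and $\check\phi(x)=\int\phi(s)e^{ixs}ds$. Then $e^{i\ell x}|\check\phi|^2$ belongs to the Hardy space $H^1$ of the upper half-plane. By (9), $(\omega-G)(x+i\varepsilon)\in e^{i\ell x}H^\infty$. Functions in $H^1$ have integral zero, so
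$$\operatorname{Re}\int\omega(x+i\varepsilon)|\check\phi|^2dx=\operatorname{Re}\int G(x+i\varepsilon)|\check\phi|^2dx\ge0.$$
Apply Plancherel's theorem and let $\varepsilon\to0$. This gives $\operatorname{Re}W_\ell\ge0$.

Suppose $(W_t\pm i\mathcal R)\phi=0$ with $\phi\ne0$. Since $\mathcal R$ is self-adjoint, $\operatorname{Re}\langle W_t\phi,\phi\rangle=0$. All small translates of $\phi$ then lie in the kernel of the nonnegative operator $\operatorname{Re}W_\ell$. They are linearly independent. This is impossible, because $\operatorname{Re}W_\ell$ is the identity plus a compact operator.

So $W_t\pm i\mathcal R$ is injective. It is a compact perturbation of the invertible operator $1\pm i\mathcal R$, and is therefore invertible. ∎

### A Lax pair

For $0\le t<\ell$, define
$$A_\pm(z)=\cos\Big(\frac{tz}2\pm\frac\pi4\Big)+\int_{-t/2}^{t/2}\phi_\pm(s)e^{izs}ds,$$
where $\phi_\pm$ solves
$$(W_t\pm i\mathcal R)\phi_\pm=-\tfrac12e^{\mp i\pi/4}m(s+t/2).$$
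Rescaling the interval to $(-1,1)$ shows that $A_\pm$ depends analytically on $t\in[0,\ell)$, including at $t=0$.

The function $\omega A_\pm(z)\pm iA_\pm(-z)$ is the Fourier–Laplace transform of a measure on $[-t/2,\infty)$. The point masses at $-t/2$ cancel, and the equation for $\phi_\pm$ says that the measure vanishes on $(-t/2,t/2)$. Hence
$$\omega A_\pm(z)\pm iA_\pm(-z)=O(e^{-ty/2})\qquad(y\ge1).\tag{12}$$

Introduce the matrices
$$\mathsf J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad\mathsf S=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\mathsf D=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
They satisfy $[\mathsf J,\mathsf D]=2\mathsf S$, $[\mathsf S,\mathsf J]=2\mathsf D$ and $[\mathsf S,\mathsf D]=2\mathsf J$. With $\vartheta=tz/2+\pi/4$, put
$$\mathcal A=\begin{pmatrix}A_+(z)&-A_+(-z)\\A_-(z)&A_-(-z)\end{pmatrix},\qquad\Psi=\mathcal A\rho^{\mathsf D},\qquad Y=\Psi e^{-\vartheta\mathsf J}.$$
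We have $\Psi(-z)=-\mathsf D\Psi(z)\mathsf S$, and $e^{\vartheta\mathsf J}$ has the same symmetry. Thus $Y(-z)=\mathsf DY(z)\mathsf D$.

The vector
$$Y\binom1{-i}=e^{-i\vartheta}\rho^{-1}\binom{\omega A_+(z)+iA_+(-z)}{\omega A_-(z)-iA_-(-z)}$$
is bounded for $|z|\ge2$. For $y\ge1$ this is (12), and for $y\le1$ it follows from $|A_\pm|\le Ce^{t|y|/2}$. By the symmetry, $Y\binom1i$ is bounded too. So $Y$ is holomorphic at $\infty$.

On the real axis, the Riemann–Lebesgue lemma gives $\mathcal A=e^{\vartheta\mathsf J}+o(1)$. Hence
$$Y=\mathrm{Id}+Y_1/z+\cdots,$$
and $Y_1$ is off-diagonal by the symmetry. Liouville's theorem gives $\det\mathcal A=\det Y=1$.

It follows that the matrices
$$\mathsf U=\Psi_t\Psi^{-1}=\mathcal A_t\mathcal A^{-1},$$
$$\mathsf B=(z^2-1)\Psi_z\Psi^{-1}=(z^2-1)\mathcal A_z\mathcal A^{-1}-\mu\mathcal A\mathsf D\mathcal A^{-1}$$
are entire in $z$. Substitute $\Psi=Ye^{\vartheta\mathsf J}$ and expand at infinity. Defining $r$ by $[Y_1,\mathsf J]=2r\mathsf D$, we obtain
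$$\mathsf U=\frac z2\mathsf J+r\mathsf D,\qquad\mathsf B=\frac t2(z^2-1)\mathsf J+trz\,\mathsf D-a\mathsf S+b\mathsf J.$$
The constant term of $\mathsf B$ is off-diagonal because $\mathsf B(-z)=-\mathsf D\mathsf B(z)\mathsf D$. The coefficients $r,a,b$ are analytic on $[0,\ell)$. At $t=0$ we have $\mathcal A=e^{\pi\mathsf J/4}$, so $\mathsf B=-\mu\mathsf S$.

Equality of the mixed derivatives of $\Psi$ reads $\mathsf B_t-(z^2-1)\mathsf U_z=[\mathsf U,\mathsf B]$. Comparing coefficients gives
$$(tr)'=a,\qquad a'=r(2b-t),\qquad b'=2ra,\qquad a(0)=\mu,\quad b(0)=0.\tag{13}$$
These equations determine the Taylor series of $r,a,b$ at $0$ recursively.

On the other hand, let $\psi$ solve (1) with $\nu=2\mu-1$. Direct differentiation shows that
$$r=\tfrac12(\psi'+\cosh\psi),\quad a=tr\sinh\psi+\mu\cosh\psi,\quad b=tr\cosh\psi+\mu\sinh\psi$$
solve (13). By analyticity,
$$2r=\psi'+\cosh\psi\qquad\text{for }0\le t<\min(\ell,T(\nu)).\tag{14}$$

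### Proof of Theorem 1(a)

Suppose $T(\nu)<\ell$. Since $\psi'>0$, equation (14) bounds $\psi$ and $\psi'$ on $[0,T(\nu))$. The solution then extends beyond $T(\nu)$, a contradiction.

Suppose $T(\nu)>\ell$. By (14), $r$ extends continuously to $[0,\ell]$. The equation $\mathcal A_t=\mathsf U\mathcal A$ shows that, as $t\uparrow\ell$, $\mathcal A$ converges locally uniformly to an entire matrix of determinant $1$. So $Y$ converges uniformly on $|z|=2$, and by the maximum principle on $|z|\ge2$. The limit still satisfies $Y(\infty)=\mathrm{Id}$.

At $t=\ell$, consider the row vector
$$\mathbf p=(\Phi(z),-\Phi(-z))\,\rho^{\mathsf D}e^{-\vartheta\mathsf J}.$$
By (11), $\mathbf p\binom1{\mp i}=g(\pm z)$, so $\mathbf p(\infty)=0$. Hence the entire vector function
$$(\Phi(z),-\Phi(-z))\,\mathcal A^{-1}=\mathbf pY^{-1}$$
tends to zero at infinity. This forces $\Phi\equiv0$, a contradiction.

We have proved that
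$$T\big(1/\Lambda(\ell)-1\big)=\ell\qquad\text{for every }\ell>0.\tag{15}$$

The function $\Lambda$ is nondecreasing and has limits $0$ at $0$ and $1$ at $\infty$. Also $\Lambda(\ell)/\ell$ is nonincreasing, because for $0<\alpha<1$ any $E$ has a subset of measure $\alpha|E|$ carrying at least $\alpha\int_E|f|$. So $\Lambda$ is continuous, and $1/\Lambda-1$ takes every positive value. By (15), it is a decreasing bijection with inverse $T$. ∎

## 5. Proof of Theorem 1(c)

We study (1) as $\nu\to0$. The function
$$\psi_0(t)=\int_0^{\pi/2}\sinh(t\cos\theta)\,d\theta$$
solves $(t\psi_0')'=t\psi_0+1$, and $\psi_0\sim\sqrt{\pi/(8t)}\,e^t$ as $t\to\infty$.

Write $\psi=\nu\psi_0q$, so that $q(0)=1$. The right side of (1) is at least $t\psi+\nu$. Comparing the twice-integrated equations therefore gives $q\ge1$. As long as $q\le2$ and $\nu\psi_0\le1$,
$$(t\psi_0^2q')'=t\psi_0^2q\Big(\frac{\sinh2\psi}{2\psi}-1\Big)+\psi_0(\cosh\psi-q)\le C\nu^2\psi_0^2\,(t\psi_0^2+\psi_0).$$
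Integration gives $q'\le C\nu^2e^{2t}/(1+t)$, and then
$$1\le q\le1+C\nu^2(1+\psi_0^2).\tag{16}$$
By continuity, there is an absolute $\delta_0>0$ such that $\psi$ exists and (16) holds whenever $\nu\le\delta_0$ and $\nu\psi_0(t)\le\delta_0$.

Define $t_\nu$ by $\nu\psi_0(t_\nu)=1$. Then $t_\nu\to\infty$ and $\nu\psi_0(t_\nu+s)\to e^s$. By (16) and (1), the functions $\psi(t_\nu+s)$ are precompact in $C^1_{\rm loc}(-\infty,\log\delta_0)$. Every limit $\varphi$ solves $\varphi''=\sinh\varphi\cosh\varphi$ and satisfies $\varphi\sim e^s$ as $s\to-\infty$. The first integral gives $\varphi'=\sinh\varphi$, so
$$\varphi(s)=2\operatorname{artanh}(e^s/2).$$
By continuous dependence, the convergence extends to all $s<\log2$. In particular $\liminf(T(\nu)-t_\nu)\ge\log2$.

For the reverse bound, fix $s<\log2$. For small $\nu$ we have $\psi'>\frac12\sinh\psi$ at $t_\nu+s$. This inequality persists, since at a point of equality with $t\ge1$,
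$$(\psi'-\tfrac12\sinh\psi)'\ge\sinh\psi\,(\tfrac34\cosh\psi-\tfrac12)>0.$$
Therefore
$$\limsup_{\nu\to0}\,(T(\nu)-t_\nu)\le s+2\int_{\varphi(s)}^\infty\frac{dx}{\sinh x}.$$
The right side tends to $\log2$ as $s\uparrow\log2$.

Thus $T(\nu)-t_\nu\to\log2$, and so $\nu\psi_0(T(\nu))\to2$. With $\ell=T(\nu)$,
$$1-\Lambda(\ell)=\frac\nu{1+\nu}\sim\frac2{\psi_0(\ell)}\sim4\sqrt{2\ell/\pi}\;e^{-\ell}.\qquad∎$$
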